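\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\numberwithin{equation}{section}
\def\dd{{\rm d}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\newcommand{\R}{{\mathord{\mathbb R}}}
\newcommand{\lanbox}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{{\bf SOLITON RESOLUTION FOR THE KELLER-SEGEL EQUATION VIA THE LOGARITHMIC HLS INEQUALITY}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the optimizers of the sharp Log-HLS inequality are the only non-zero eternal solutions of finite mass of the parabolic-elliptic Keller-Segel equation in the plane. We deduce soliton resolution, in continuous time, for all non-negative integrable initial data of mass at least $8\pi$.
\end{abstract}

\noindent{\bf keywords:} Log-HLS inequality $|$ Keller-Segel $|$ Liouville theorem $|$ Soliton resolution.

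\section{Introduction}

We show that the optimizers of the sharp logarithmic Hardy-Littlewood-Sobolev (Log-HLS) inequality are the only shapes into which a solution of the two dimensional Keller-Segel equation can concentrate. The main step is a Liouville theorem (Theorem~\ref{liou}): a non-zero solution of finite mass that exists for all positive and negative times is a time independent optimizer. From this we obtain soliton resolution at and above the critical mass (Theorem~\ref{res}). As $t$ approaches the maximal time of existence, the solution decomposes into finitely many rescaled optimizers, a fixed integrable function, and an error that tends to zero in $L^1$. The decomposition holds along all times. It requires no symmetry, no moments, and no assumption on the free energy.

We write $B(a,r)$ for the open disc of center $a$ and radius $r$, and $\|f\|_p$ for the norm of $L^p(\R^2)$. Integrals with no stated domain are over $\R^2$. Measures of bounded mass converge {\em vaguely} if their integrals against compactly supported continuous functions converge.

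\subsection{The sharp Log-HLS inequality}

Let $f\geq 0$ have mass $\int f\,\dd x=8\pi$, and suppose that $f\log f$ and $f\log(e+|x|^2)$ are integrable. Define
\begin{equation}\label{Fdef}
\F[f]:=\int f\log f\,\dd x+\frac1{4\pi}\iint f(x)\log|x-y|\,f(y)\,\dd x\,\dd y\ .
\end{equation}
This functional is unchanged by translations and by dilations that preserve the mass. The {\em Log-HLS inequality}, due to Carlen and Loss \cite{CL} and Beckner \cite{Be}, says that
\begin{equation}\label{loghls}
\F[f]\geq\F[U]\ ,\qquad U(x):=\frac8{(1+|x|^2)^2}\ ,
\end{equation}
with equality exactly when $f$ is one of the functions
$$
U_{\lambda,a}(x):=\lambda^{-2}U\big((x-a)/\lambda\big)\ ,\qquad \lambda>0\ ,\ a\in\R^2\ .
$$
We call these functions {\em bubbles}. By a theorem of Chen and Li \cite{ChLi}, they are also the only smooth, positive, integrable solutions of $-\Delta\log f=f$.

Carlen, Carrillo and Loss \cite{CCL} proved (\ref{loghls}) by following $\F$ along a fast diffusion flow. They noted that the landscape of $\F$ is therefore very simple, and that their flow is dual to the Wasserstein gradient flow of $\F$, which is the Keller-Segel equation at its critical mass. Our concern is the extent to which this landscape controls the Keller-Segel dynamics, including that of solutions for which $\F$ is infinite or the mass is not critical.

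\subsection{The Keller-Segel equation}

The equation is
\begin{equation}\label{ks}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla c)\ ,\qquad
\nabla c(x,t)=-\frac1{2\pi}\int\frac{x-y}{|x-y|^2}\,\rho(y,t)\,\dd y\ .
\end{equation}
By a {\em solution} on an interval $I$ we mean a non-negative classical solution that belongs to $C(I;L^1)$ and is bounded on $\R^2\times J$ for each compact $J\subset I$. Its mass $M$ is constant, and if $M>0$ it is strictly positive at interior times. It is {\em ancient} if $I$ is unbounded below, and {\em eternal} if $I=\R$. The {\em rescaling of $\rho$ by $r$ about $(z,t_0)$} is
$$
r^2\rho(z+rx,\,t_0+r^2t)\ ,
$$
which is a solution of the same mass. Every bubble is a stationary solution.

Each non-negative $\rho_0\in L^1$ is the initial value of a unique mild solution on a maximal interval $(0,T)$. It is a solution in the above sense, and it is unbounded as $t\uparrow T$ if $T<\infty$. Moreover, $T=\infty$ if and only if $M\leq 8\pi$. In this generality the result is due to Wei \cite{Wei}; see also \cite{BDP,BM}.

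We need three known identities. The first is the symmetrized weak formulation \cite{SS}. If $\phi$ is bounded together with its first two derivatives, then
\begin{equation}\label{weak}
\frac{\dd}{\dd t}\int\phi\rho\,\dd x=\int\rho\,\Delta\phi\,\dd x-\frac1{4\pi}\iint K_\phi(x,y)\rho(x)\rho(y)\,\dd x\,\dd y\ ,
\end{equation}
where $K_\phi(x,y)=(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)/|x-y|^2$. In particular,
\begin{equation}\label{lip}
\left|\frac{\dd}{\dd t}\int\phi\rho\,\dd x\right|\leq C_M\|D^2\phi\|_\infty\ ,
\end{equation}
with $C_M$ depending only on an upper bound for the mass.

The second identity underlies the monotonicity formula of \cite{Wei}. Fix $s\in\R$, and for $t<s$ put
$$
\tau=s-t\ ,\qquad G(x)=e^{-|x|^2/4\tau}\ ,\qquad H(t)=\int G\rho(x,t)\,\dd x\ .
$$
Then $(\partial_t+\Delta)G=-G/\tau$, and
\begin{equation}\label{Wdef}
-4\tau K_G=G(x)+G(y)-W\ ,\qquad W(x,y):=\frac{(G(x)-G(y))(|y|^2-|x|^2)}{|x-y|^2}\ .
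\end{equation}
Thus (\ref{weak}) gives
\begin{equation}\label{gauss}
\tau H'=\Big(\frac M{8\pi}-1\Big)H-\frac1{16\pi}\iint W(x,y)\rho(x)\rho(y)\,\dd x\,\dd y\ .
\end{equation}
The kernel satisfies
\begin{equation}\label{Wbound}
0\leq W(x,y)\leq16\,\big(2-G(x)-G(y)\big)\ .
\end{equation}
To see the upper bound, take $4\tau=1$ and $|y|<|x|$, and use $|x-y|\geq|x|-|y|$. If $|y|\leq|x|/2$, then $W\leq3(1-G(x))$. Otherwise, the mean value theorem gives $W\leq4|x|^2e^{-|x|^2/4}\leq16(1-G(x))$.

When $M=8\pi$ it is convenient to use
$$
q(\tau,t):=\int\big(1-e^{-|x|^2/4\tau}\big)\rho(x,t)\,\dd x\ ,
$$
which measures the mass lying beyond distance $\sqrt\tau$ from the origin. By (\ref{gauss}) and (\ref{Wbound}), $0\leq\tau\frac{\dd}{\dd t}q(s-t,t)\leq16\,q(s-t,t)$. Hence, for $h>0$,
\begin{equation}\label{qmon}
q(\tau+h,t-h)\leq q(\tau,t)\leq(1+h/\tau)^{16}\,q(\tau+h,t-h)\ .
\end{equation}

The third identity is the dissipation of $\F$. Suppose that $M=8\pi$, and that $\int|x|^\gamma\rho\,\dd x$ is finite at one time, for some $0<\gamma\leq1$. By (\ref{lip}) and truncation, this moment is locally bounded in $t$. Then for $t_0<t_1$,
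\begin{equation}\label{diss}
\F[\rho(\cdot,t_0)]-\F[\rho(\cdot,t_1)]=\int_{t_0}^{t_1}\!\!\int\rho\,|\nabla\log\rho-\nabla c|^2\,\dd x\,\dd t\ .
\end{equation}
The usual computation \cite{BDP} is justified by cutoffs, because $\rho$ and $\nabla c$ are bounded, and $\rho\log\rho$ and $\rho\log(e+|x|^2)$ are integrable, locally uniformly in $t$.

\subsection{Concentration of solutions}

Bubbles are known to describe several classes of solutions. Consider first $M=8\pi$. Blanchet, Carlen and Carrillo \cite{BCC} used the second Lyapunov function described in \cite{CCL} to prove convergence to a fixed bubble, for data of finite relative entropy with respect to that bubble. Carlen and Figalli \cite{CF} obtained a rate. Data with a finite second moment concentrate in infinite time \cite{BCM}, along a shrinking bubble \cite{DDDMW,BC}. Other solutions wander among bubbles of different scales \cite{LNY}. For $M>8\pi$, solutions that blow up with a bubble profile were constructed in \cite{HV,RS,CGMN}, and solutions in which two bubbles collide in \cite{CGMN2}. Radial blow-up is studied in \cite{Miz}.

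For general solutions, the closest results are those of Senba and Suzuki \cite{SS}, Suzuki \cite{Su}, and Chen, Li and Wang \cite{CLW}. At the blow-up time the solution forms finitely many point masses, each a multiple of $8\pi$. On the parabolic scale $\sqrt{T-t}$ these split into point masses equal to $8\pi$. Also, a non-zero eternal solution has mass $8\pi$. Lemmas~\ref{mass}, \ref{reg}, \ref{tri} and \ref{resid} below are versions of the results in these works, and we include proofs to keep the paper self-contained. To our knowledge, it has remained open whether eternal solutions are stationary, and what a general solution looks like inside the point masses. For the harmonic map heat flow, a continuous time decomposition of the kind we prove is due to Jendrej, Lawrie and Schlag \cite{JLS}.

The obstacle is that (\ref{diss}) is not available. An eternal solution that arises as a limit of rescalings comes with no information on its decay, so $\F$ might be infinite for it. The new point here is that the last term in (\ref{gauss}), which is discarded in deriving monotonicity, is coercive on eternal solutions. This forces a uniform polynomial tail, and makes $\F$ a continuous function on a compact set. We then {\em maximize} $\F$ over this set.

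\section{Eternal solutions are Log-HLS optimizers}

\begin{thm}\label{liou}
Let $\rho$ be a non-zero eternal solution of (\ref{ks}). Then there are $\lambda>0$ and $a\in\R^2$ such that $\rho(\cdot,t)=U_{\lambda,a}$ for all $t$.
\end{thm}

Call a positive continuous function $f$ of mass $8\pi$ {\em normalized} if
$$
\int_{B(0,1)}f\,\dd x=\max_{a\in\R^2}\int_{B(a,1)}f\,\dd x=4\pi\ .
$$
Any positive continuous function of mass $8\pi$ can be normalized by a translation and a dilation, and $U$ is the only normalized bubble. Let $\K$ be the set of normalized functions of the form $\rho(\cdot,0)$, with $\rho$ an eternal solution. We use two facts about this set.

\begin{lm}\label{compact}
Every non-zero eternal solution has mass $8\pi$. The set $\K$ is compact in $L^1$, and there is a constant $A\geq1$ with $\|f\|_\infty\leq A$ for all $f\in\K$.
\end{lm}

\begin{lm}\label{tail}
There are constants $0<\gamma\leq1$ and $C$ such that for all $f\in\K$ and $R\geq1$,
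$$
\int_{|x|>R}f\,\dd x\leq CR^{-2\gamma}\ .
$$
\end{lm}

Lemma~\ref{compact} is proved in the next section, independently of this one. Lemma~\ref{tail} is proved below.

\medskip
\noindent{\bf Proof of Theorem~\ref{liou}:} The functions in $\K$ are bounded by $A$, and their moments of order $\gamma$ are uniformly bounded. For small $\epsilon>0$, the bound $f|\log f|\leq C_\epsilon f^{1-\epsilon}$ and H\"older's inequality show that the tails of the entropy integral are uniformly small. The same two properties control the singularity and the growth of $\log|x-y|$. Thus $\F$ is finite on $\K$, and continuous for the $L^1$ norm.

By compactness, $\F$ attains its {\em maximum} over $\K$, say at $\bar\rho(\cdot,0)$, where $\bar\rho$ is eternal. For every $t$, a translate and dilate of $\bar\rho(\cdot,t)$ lies in $\K$, because rescalings of eternal solutions are eternal. Therefore
$$
\F[\bar\rho(\cdot,t)]\leq\F[\bar\rho(\cdot,0)]\qquad\text{for all }t\ .
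$$
Comparing this with (\ref{diss}), we see that $\nabla\log\bar\rho=\nabla\bar c$ for $t\leq0$. Hence $-\Delta\log\bar\rho=\bar\rho$ at $t=0$, and $\bar\rho(\cdot,0)$ is a bubble.

The maximum of $\F$ over $\K$ is thus $\F[U]$. By (\ref{loghls}) and its cases of equality, $\K=\{U\}$. It follows that a non-zero eternal solution is a bubble at each time. The right hand side of (\ref{ks}) then vanishes, so the bubble does not depend on time. \lanbox

Lemma~\ref{tail} rests on a reverse of the upper bound (\ref{Wbound}). No such reverse holds pointwise, since $W$ vanishes when $|x|=|y|$. It does hold on average, for a density whose core is not squeezed onto a circle.

\begin{lm}\label{coer}
For each $A\geq1$ there is $\kappa>0$ with the following property. Let $f\geq0$ have mass $8\pi$, and suppose that for some $a\in\R^2$ and $\lambda>0$,
$$
\int_{B(a,\lambda)}f\,\dd x=4\pi\ ,\qquad f\leq A\lambda^{-2}\ ,\qquad |a|+\lambda\leq6\sqrt\tau\ .
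$$
Then, with $G$ and $W$ as in (\ref{Wdef}),
$$
\iint W(x,y)f(x)f(y)\,\dd x\,\dd y\geq\kappa\int(1-G)f\,\dd x\ .
$$
\end{lm}

\noindent{\bf Proof:} By scaling, we may take $4\tau=1$. Put $D=B(a,\lambda)$ and $b=|a|+\lambda\leq3$. The constants $\kappa_i>0$ below depend only on $A$. For $0\leq v\leq9$ and $u\geq0$, one has $(e^{-v}-e^{-u})/(u-v)\geq\kappa_1/(1+u)$. Hence for $y\in D$ and all $x$,
\begin{equation}\label{Wlow}
W(x,y)\geq\frac{\kappa_1}{1+|x|^2}\,\frac{(|x|-|y|)^2(|x|+|y|)^2}{|x-y|^2}\ .
\end{equation}

Suppose first that $|x|\geq2b$ and $y\in D$. The second fraction in (\ref{Wlow}) is at least $(|x|-|y|)^2\geq|x|^2/4$. Since $1-e^{-u}\leq2u/(1+u)$, integration over these pairs gives
\begin{equation}\label{outer}
\iint Wff\geq\kappa_2\int_{|x|\geq2b}(1-G)f\,\dd x\ .
\end{equation}

Next take both points in $D$, and let $\epsilon=1/(2A)$. Every circle meets $D$ in a set of length at most $2\pi\lambda$. So for fixed $y$, the set of $x\in D$ with $\big||x|-|y|\big|\leq\epsilon\lambda$ has area at most $4\pi\epsilon\lambda^2$, and it carries mass at most $2\pi$. The remaining points $x\in D$ carry mass at least $2\pi$, and they satisfy
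$$
\big||x|-|y|\big|>\epsilon\lambda\ ,\qquad|x-y|\leq2\lambda\ ,\qquad
|x|+|y|\geq\max\{\epsilon\lambda,\,2|a|-2\lambda\}\geq\epsilon b/3\ .
$$
For such pairs, (\ref{Wlow}) gives $W\geq\kappa_3b^2$. Since $1-G\leq4b^2$ on $B(0,2b)$,
\begin{equation}\label{inner}
\iint Wff\geq8\pi^2\kappa_3b^2\geq\kappa_4\int_{|x|<2b}(1-G)f\,\dd x\ .
\end{equation}
Add (\ref{outer}) and (\ref{inner}) to conclude. \lanbox

\noindent{\bf Proof of Lemma~\ref{tail}:} Let $\rho$ be eternal, with $\rho(\cdot,0)\in\K$. As $\K$ is compact in $L^1$, there is $\tau_0$, independent of $\rho$, such that $q(\tau_0,0)\leq\pi$.

Let $t\leq0$ and $\tau=\tau_0-t$. By (\ref{qmon}), $q(\tau,t)\leq\pi$. So $\rho(\cdot,t)$ has mass at most $\pi/(1-e^{-1})<2\pi$ outside $B(0,2\sqrt\tau)$. Choose $a$ and $\lambda$ so that $\lambda^2\rho(a+\lambda x,t)$ is normalized. This function lies in $\K$, and hence $\rho(\cdot,t)\leq A\lambda^{-2}$. The disc $B(0,2\sqrt\tau)$ has mass greater than $4\pi$, so $\lambda\leq2\sqrt\tau$. The disc $B(a,\lambda)$ has mass $4\pi$, so it meets $B(0,2\sqrt\tau)$. Thus $|a|+\lambda\leq6\sqrt\tau$, and Lemma~\ref{coer} applies.

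With $\gamma=\min\{1,\kappa/16\pi\}$, the identity (\ref{gauss}) now yields
$$
\tau\,\frac{\dd}{\dd t}\,q(\tau_0-t,t)\geq\gamma\,q(\tau_0-t,t)\qquad\text{for all }t\leq0\ .
$$
Integrating backward from $t=0$,
\begin{equation}\label{past}
q(\tau_0+h,-h)\leq\pi\Big(\frac{\tau_0}{\tau_0+h}\Big)^\gamma\qquad\text{for all }h>0\ .
\end{equation}

This is a bound in the distant past, and we carry it back to the present with the second inequality in (\ref{qmon}). Since $q$ decreases in its first argument, for $h\geq\tau_0$ we have
$$
q(h,0)\leq2^{16}q(2h,-h)\leq2^{16}q(\tau_0+h,-h)\leq Ch^{-\gamma}\ .
$$
Taking $h=R^2$ proves the lemma. \lanbox

\section{Limits of solutions and the mass $8\pi$}

We now supply the compactness that was used above. Let $\rho_n$ be solutions with bounded masses, such that each compact subinterval of an interval $I$ eventually lies in their intervals of definition. By (\ref{lip}) and the Arzel\`a-Ascoli theorem, a subsequence converges vaguely, locally uniformly in $t\in I$, to a family of finite measures $\mu(t)$. We call such a family a {\em limit flow} on $I$.

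The estimate (\ref{lip}) passes to the limit for compactly supported $\phi$. Applying it to $\phi(x/R)$ and letting $R\to\infty$, we see that the mass $m$ of $\mu(t)$ is constant. Hence $\mu(t)$ is continuous in $t$ against all bounded continuous functions. Note that $m$ may be smaller than the masses of the $\rho_n$.

\begin{lm}\label{mass}
Let $\mu$ be a limit flow on $I$ with mass $m>0$.

\smallskip
\noindent{\rm(a)} If $I$ is unbounded below, then $m\geq8\pi$. If $I$ is unbounded above, then $m\leq8\pi$.

\smallskip
\noindent{\rm(b)} If $m=8\pi$ and $\mu(t_0)=8\pi\delta_z$ for one $t_0$, then $\mu(t)=8\pi\delta_z$ for all $t\in I$.

\smallskip
\noindent{\rm(c)} If $t_0$ is interior to $I$, then every atom of $\mu(t_0)$ has mass $8\pi$.
\end{lm}

\noindent{\bf Proof:} Let $H(t)=\int G\,\dd\mu(t)$, which is locally Lipschitz for $t<s$, and let $Q=m-H$. The kernel $K_G(x,y)$ tends to zero as $|x|+|y|\to\infty$. So in the double integral in (\ref{weak}), with $\phi=G$, we may multiply $\rho_n$ by a continuous cutoff at radius $R$. The error tends to zero as $R\to\infty$, uniformly in $n$. Now insert the continuous upper and lower bounds for $K_G$ given by (\ref{Wdef}) and (\ref{Wbound}), integrate in time, and let $n\to\infty$ and then $R\to\infty$. With $\beta=m/8\pi-1$, we obtain for almost every $t<s$
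\begin{equation}\label{limgauss}
\beta H-\frac{2m}\pi\,Q\leq\tau H'\leq\beta H\ .
\end{equation}

If $\beta<0$, the upper bound gives
$$
H(t)\leq m\Big(\frac{s-t}{s-t_0}\Big)^{|\beta|}\qquad\text{for }t_0<t<s\ .
$$
Since $H(t)>0$, we cannot let $t_0\to-\infty$. If $\beta>0$, the lower bound shows that there is $Q_*>0$, independent of $s$, such that $\tau Q'\leq-\beta m/2$ whenever $Q\leq Q_*$. Fix $t_0$, and take $s$ so large that $Q(t_0)<Q_*$. Were $I$ unbounded above, $Q$ would tend to $-\infty$ as $t\uparrow s$, which is absurd. This proves (a).

For (b), translate $z$ to the origin. Then $Q(t_0)=0$ for every $s>t_0$, and $0\leq\tau Q'\leq16Q$. So $Q$ vanishes for all $t<s$.

For (c), let $z$ be an atom of $\mu(t_0)$ with mass $m_0$. If $r_n\to0$ slowly enough, the rescalings of $\rho_n$ by $r_n$ about $(z,t_0)$ converge vaguely to $m_0\delta_0$ at time $0$. A subsequence of them defines a limit flow on $\R$ of mass $m_0$, and $m_0=8\pi$ by (a). \lanbox

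Part (a) leads to a local regularity criterion with the sharp threshold.

\begin{lm}\label{reg}
Given $M,\eta>0$, there are $\theta>0$ and $C$ with the following property. Let $\rho$ be a solution on $I\supset[-1,0]$, of mass at most $M$, with
$$
\int_{B(0,1)}\rho(x,0)\,\dd x\leq8\pi-\eta\ .
$$
Then $\rho$, $|\nabla c|$ and a H\"older norm of $\rho$ are bounded by $C$ on $B(0,\theta)\times(I\cap[-\theta^2,\theta^2])$.
\end{lm}

\noindent{\bf Proof:} A local bound on $\rho$, together with the bound on the mass, gives a bound on $\nabla c$ in a smaller set. The interior estimates for linear parabolic equations \cite{AS} then give a H\"older bound. It therefore suffices to bound $\rho$.

By (\ref{lip}), the mass in $B(0,1/2)$ stays below $8\pi-\eta/2$ on a time interval about $0$ that depends only on $M$ and $\eta$. After a rescaling, we are left with the following claim: if $\rho$ is a solution on $[-1,0]$ of mass at most $M$, and its mass in $B(0,1)$ never exceeds $8\pi-\eta/2$, then
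$$
d^2\rho\leq C\quad\text{on }B(0,1)\times[-1,0]\ ,\qquad\text{where }d(x,t):=\min\{1-|x|,\sqrt{1+t}\}\ .
$$

Suppose that this fails along a sequence $\rho_n$. Let $(x_n,t_n)$ maximize $d^2\rho_n$, and put $d_n=d(x_n,t_n)$ and $r_n=\rho_n(x_n,t_n)^{-1/2}$, so that $d_n/r_n\to\infty$. The rescaling of $\rho_n$ by $r_n$ about $(x_n,t_n)$ equals $1$ at $(0,0)$. It is at most $4$ for $|x|\leq d_n/(2r_n)$ and $-d_n^2/(2r_n^2)\leq t\leq0$. By the H\"older estimate, a subsequence converges locally uniformly to a non-zero limit flow on $(-\infty,0]$. Its mass is at most $8\pi-\eta/2$, contrary to Lemma~\ref{mass}(a). \lanbox

\begin{lm}\label{tri}
Let $\rho_n$ converge to a limit flow $\mu$ on $\R$. Then one of the following holds:

\smallskip
\noindent{\rm(i)} $\mu=0$;

\smallskip
\noindent{\rm(ii)} $\mu(t)=8\pi\delta_z$ for some $z$ and all $t$;

\smallskip
\noindent{\rm(iii)} $\mu$ is an eternal solution of mass $8\pi$, and $\rho_n\to\mu$ locally uniformly on $\R^2\times\R$.
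\end{lm}

\noindent{\bf Proof:} If $\mu\neq0$, its mass is $8\pi$. If some $\mu(t)$ has an atom, parts (c) and (b) of Lemma~\ref{mass} give (ii). Suppose that there are no atoms, and let $J$ be a compact interval. The measures $\mu(t)$, $t\in J$, form a weakly compact family of atomless measures. So there is $r>0$ such that they give mass at most $2\pi$ to every disc of radius $2r$.

For each $z$ and all large $n$, the mass of $\rho_n(\cdot,t)$ in $B(z,r)$ is then at most $4\pi$ for all $t\in J$. By Lemma~\ref{reg}, the convergence is locally uniform, and $\mu$ has a continuous density bounded by $Cr^{-2}$ on $\R^2\times J$. This density is continuous in time with values in $L^1$, since its mass is constant.

For compactly supported $\phi$, the kernel $K_\phi$ is bounded, continuous off the diagonal, and vanishes at infinity. Hence (\ref{weak}) passes to the limit. A bounded weak solution is classical by parabolic regularity, and (iii) follows. \lanbox

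\noindent{\bf Proof of Lemma~\ref{compact}:} An eternal solution is itself a limit flow on $\R$, so its mass is $0$ or $8\pi$. The bound $A$ comes from Lemma~\ref{reg} with $\eta=4\pi$, applied about every point.

Let $\rho_n$ be eternal with $\rho_n(\cdot,0)\in\K$, and pass to a limit flow $\mu$. Then
\begin{equation}\label{norm}
\mu(0)\big(\overline{B(0,1)}\big)\geq4\pi\ ,\qquad\mu(0)\big(B(a,1)\big)\leq4\pi\quad\text{for all }a\ .
\end{equation}
This excludes (i) and (ii) in Lemma~\ref{tri}. In case (iii), (\ref{norm}) says that $\mu(0)\in\K$. As no mass is lost, the convergence at time $0$ also holds in $L^1$. \lanbox

\section{Soliton resolution via the Liouville theorem}

We now return to the Cauchy problem.

\begin{thm}\label{res}
Let $\rho_0\in L^1(\R^2)$ be non-negative, with mass $M\geq8\pi$, and let $\rho$ be the corresponding solution of (\ref{ks}) on its maximal interval $(0,T)$.

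\smallskip
\noindent{\rm(a)} If $M=8\pi$, so that $T=\infty$, there are $\lambda(t)>0$ and $x(t)\in\R^2$ such that
$$
\lim_{t\to\infty}\big\|\rho(\cdot,t)-U_{\lambda(t),x(t)}\big\|_1=0\ ,\qquad
\lim_{t\to\infty}\frac{\lambda(t)+|x(t)|}{\sqrt t}=0\ .
$$

\noindent{\rm(b)} If $M>8\pi$, so that $T<\infty$, there are a non-negative $\rho_*\in L^1$, an integer $N\geq1$, and $\lambda_j(t)>0$, $x_j(t)\in\R^2$ for $j=1,\dots,N$, such that
\begin{equation}\label{decomp}
\lim_{t\uparrow T}\Big\|\rho(\cdot,t)-\rho_*-\sum_{j=1}^NU_{\lambda_j(t),x_j(t)}\Big\|_1=0\ .
\end{equation}
Moreover, there are a finite set $S$ and a constant $C$ such that, as $t\uparrow T$,
\begin{equation}\label{param}
\frac{\lambda_j(t)}{\sqrt{T-t}}\to0\ ,\qquad
\frac{{\rm dist}(x_j(t),S)}{\sqrt{T-t}}\leq C\ ,\qquad
\frac{|x_i(t)-x_j(t)|}{\sqrt{T-t}}\geq\frac1C\quad(i\neq j)\ .
\end{equation}
\end{thm}

By (\ref{param}), bubbles never form on top of one another, although several may converge to the same point of $S$. The proof uses two lemmas. The first looks inside a point mass, and it is here that Theorem~\ref{liou} enters.

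\begin{lm}\label{bubble}
Let $\rho_n$ be solutions on $(-1,1)$ with bounded masses. Suppose that $\rho_n(\cdot,0)\to8\pi\delta_y$ vaguely in a disc $B(y,2\delta)$. Then, along a subsequence, there are $a_n\to y$ and $\lambda_n\to0$ such that
$$
\lambda_n^2\rho_n(a_n+\lambda_nx,0)\to U(x)\qquad\text{locally uniformly.}
$$
\end{lm}

\noindent{\bf Proof:} For large $n$, choose $\lambda_n$ so that
$$
\max_{|a-y|\leq\delta}\int_{B(a,\lambda_n)}\rho_n(x,0)\,\dd x=4\pi\ ,
$$
and let $a_n$ attain the maximum. The hypothesis implies that $\lambda_n\to0$ and $a_n\to y$. The rescalings of $\rho_n$ by $\lambda_n$ about $(a_n,0)$ are defined for $|t|<\lambda_n^{-2}$. A subsequence converges to a limit flow on $\R$ that satisfies (\ref{norm}). We are thus in case (iii) of Lemma~\ref{tri}, with a normalized limit. By Theorem~\ref{liou}, this limit is $U$. \lanbox

The second lemma says that only point masses are visible on the parabolic scale.

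\begin{lm}\label{resid}
Let $\mu$ be a limit flow on $(-\infty,0)$ such that $\mu(t)\to m\delta_0$ vaguely as $t\uparrow0$. Then $m=8\pi N$ for an integer $N$, and $\mu(-1)=8\pi\sum_{j=1}^N\delta_{y_j}$ with distinct points $y_j$.
\end{lm}

\noindent{\bf Proof:} By (\ref{lip}), for compactly supported $\phi$,
\begin{equation}\label{collapse}
\Big|\int\phi\,\dd\mu(t)-m\phi(0)\Big|\leq C\|D^2\phi\|_\infty\,|t|\ .
\end{equation}
Hence $\mu$ has mass $m$. By Lemma~\ref{mass}(c), the atoms of $\mu(-1)$ form a finite set $\Sigma$, and each has mass $8\pi$. It remains to show that $\mu(-1)$ is carried by $\Sigma$.

Let $\rho_n$ be solutions converging to $\mu$. Using (\ref{collapse}), fix $z_1\notin\Sigma$ with $|z_1|>3$ so large that $\mu(t)(B(z_1,2))\leq2\pi$ for $-2\leq t<0$. Let $-1/2<t_1<0$. For large $n$, Lemma~\ref{reg} bounds $\nabla c_n$ on $B(z_1,\theta)\times[-1,t_1]$, where $\theta<1$ and the bound do not depend on $t_1$.

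Now let $z\notin\Sigma$, and join $z$ to $z_1$ by a path that avoids $\Sigma$. By Lemma~\ref{reg} again, $\rho_n$ and $\nabla c_n$ are uniformly bounded near this path, for $t$ near $-1$. Regard (\ref{ks}) as a linear equation for $\rho_n$ with bounded drift, and apply the parabolic Harnack inequality \cite{AS}, first along the path and then along the cylinder over $z_1$. For large $n$ this gives
$$
\rho_n(z,-1)\leq C_z\int_{B(z_1,\theta/2)}\rho_n(x,t_1)\,\dd x\ ,
$$
with $C_z$ independent of $n$ and $t_1$. Let $n\to\infty$ and then $t_1\uparrow0$. By (\ref{collapse}), $\rho_n(z,-1)\to0$. Since $\rho_n(\cdot,-1)$ is locally uniformly bounded off $\Sigma$, the measure $\mu(-1)$ vanishes there. \lanbox

\noindent{\bf Proof of Theorem~\ref{res}:} We begin with (a). By (\ref{qmon}) and dominated convergence,
$$
q(t,t)\leq2^{16}q(2t,0)\to0\qquad\text{as }t\to\infty\ .
$$
Thus $t\rho(\sqrt t\,x,t)\to8\pi\delta_0$. Given $t_n\to\infty$, apply Lemma~\ref{bubble} to the rescalings of $\rho$ by $\sqrt{t_n}$ about $(0,t_n)$. Since $\rho$ and $U$ have the same mass, the convergence to $U$ also holds in $L^1$. The sequence was arbitrary, so the $L^1$ distance from $\rho(\cdot,t)$ to the set of bubbles tends to zero. Choose $U_{\lambda(t),x(t)}$ to realize this distance up to $o(1)$. After dilation by $\sqrt t$, these bubbles also converge to $8\pi\delta_0$, which means that $\lambda(t)+|x(t)|=o(\sqrt t)$.

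We turn to (b). By (\ref{lip}), the measures $\rho(\cdot,t)$ are tight as $t\uparrow T$. They converge to a measure $\mu_T$ of mass $M$, and
\begin{equation}\label{final}
\Big|\int\phi\rho(x,t)\,\dd x-\int\phi\,\dd\mu_T\Big|\leq C_M\|D^2\phi\|_\infty\,(T-t)\ .
\end{equation}
Let $S$ be the finite set of points $z$ with $m_z:=\mu_T(\{z\})\geq8\pi$. By Lemma~\ref{reg}, for $t$ near $T$ the solution is bounded and equicontinuous near every point outside $S$, and it is bounded near infinity. Since $\rho$ is unbounded, $S$ is not empty. Also,
$$
\mu_T=\rho_*+\sum_{z\in S}m_z\delta_z\ ,
$$
where $\rho_*\in L^1$, and $\rho(\cdot,t)\to\rho_*$ locally uniformly off $S$.

Let $t_n\uparrow T$ and $z\in S$. Rescale $\rho$ by $\sqrt{T-t_n}$ about $(z,T)$, so that $t_n$ becomes the time $-1$. A subsequence converges to a limit flow $\mu$ on $(-\infty,0)$, and (\ref{final}) shows that $\mu(t)\to m_z\delta_0$ as $t\uparrow0$. By Lemma~\ref{resid}, $m_z=8\pi N_z$, and $\mu(-1)$ consists of $N_z$ distinct atoms of mass $8\pi$. Put $N=\sum_{z\in S}N_z$. This number does not depend on the sequence, and
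\begin{equation}\label{count}
M=\int\rho_*\,\dd x+8\pi N\ .
\end{equation}

Apply Lemma~\ref{bubble} at each of the $N$ atoms, and undo the rescaling. Along a subsequence, we obtain bubbles $U_{j,n}=U_{\lambda_{j,n},x_{j,n}}$ with the following properties. For each $R$, the discs $D_{j,n}=B(x_{j,n},R\lambda_{j,n})$ are eventually disjoint, they shrink to points of $S$, and
$$
\int_{D_{j,n}}|\rho(x,t_n)-U_{j,n}|\,\dd x\to0\ .
$$
Let $g_n=\rho_*+\sum_jU_{j,n}$. By (\ref{count}), $g_n$ and $\rho(\cdot,t_n)$ have the same mass. Hence, for any compact $E\subset\R^2\setminus S$,
\begin{align*}
\limsup_{n\to\infty}\|\rho(\cdot,t_n)-g_n\|_1
&=2\limsup_{n\to\infty}\int\big(g_n-\rho(\cdot,t_n)\big)_+\dd x\\
&\leq2\int_{\R^2\setminus E}\rho_*\,\dd x+2N\int_{|x|>R}U\,\dd x\ .
\end{align*}
The right hand side can be made arbitrarily small. As the sequence $t_n$ was arbitrary, the $L^1$ distance from $\rho(\cdot,t)-\rho_*$ to the set of sums of $N$ bubbles tends to zero. Choosing parameters that realize this distance up to $o(1)$, we obtain (\ref{decomp}).

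Finally, we verify (\ref{param}) for this choice. Take any $t_n\uparrow T$, and rescale about $z\in S$ as before. The rescalings of $\rho_*$ tend vaguely to zero. So along a subsequence, the rescaled sum of bubbles converges to $N_z$ distinct atoms of mass $8\pi$. Along a further subsequence, each rescaled bubble converges to a bubble, to an atom of mass $8\pi$, or to zero. Therefore exactly $N_z$ of them converge to atoms, and these atoms are distinct. Different points of $S$ use different bubbles, so all $N$ are accounted for. Thus no sequence of times can violate (\ref{param}). \lanbox

\section{Consequences of the rigidity}

A first consequence is that the profile at the highest point of the solution is universal. Let $M\geq8\pi$. Let $\bar x(t)$ be a point at which $\rho(\cdot,t)$ is maximal, and define $\bar\lambda(t)^2=8/\|\rho(\cdot,t)\|_\infty$. Then
\begin{equation}\label{profile}
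\bar\lambda(t)^2\rho\big(\bar x(t)+\bar\lambda(t)x,\,t\big)\to U(x)
\end{equation}
locally uniformly as $t\uparrow T$.

Indeed, Theorem~\ref{res} implies that $\bar\lambda(t)^2/\min\{t,T-t\}\to0$. So along any sequence of times, the corresponding rescalings have a subsequence that converges to a limit flow on $\R$. At time $0$ they are bounded by $8$ and equal to $8$ at the origin, and they are equicontinuous by Lemma~\ref{reg}. This excludes cases (i) and (ii) of Lemma~\ref{tri}. By Theorem~\ref{liou}, the limit is a bubble whose maximum is $8$ and is attained at the origin, and this bubble is $U$.

Next, the same arguments describe ancient solutions. Let $\rho$ be a non-zero solution on $(-\infty,0]$, of mass $M$, and let $t_n\to-\infty$. By (\ref{lip}), any limit of the rescalings of $\rho$ by $\sqrt{|t_n|}$ about $(0,0)$ satisfies the hypothesis of Lemma~\ref{resid} with $m=M$. Hence $M=8\pi N$, as is known from \cite{CLW}. The proof of (\ref{decomp}), with $\rho_*=0$, now shows that the $L^1$ distance from $\rho(\cdot,t)$ to the sums of $N$ bubbles tends to zero as $t\to-\infty$. If $N=1$, the solution extends to all positive times, and Theorem~\ref{liou} applies. Thus {\em every non-zero ancient solution of mass less than $16\pi$ is a stationary bubble}. In particular, a solution of critical mass that is not a Log-HLS optimizer has a finite past.

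Finally, our arguments use compactness, and they give no rates. In case (a) of Theorem~\ref{res}, the scale $\lambda(t)$ may tend to zero, converge or oscillate \cite{BCM,BCC,LNY}, so that the modulation cannot be removed. In case (b), we do not determine which scales $\lambda_j(t)$ can occur, nor which values of $N_z$. Theorem~\ref{res} reduces these questions, for arbitrary data, to the study of solutions that are $L^1$-close to finitely many well separated bubbles on a fixed background.

\begin{thebibliography}{99}

\bibitem{AS}
D.G.~Aronson and J.~Serrin, {\em Local behavior of solutions of quasilinear parabolic equations}, Arch. Rational Mech. Anal., 25 (1967), pp.~81--122.

\bibitem{Be}
W.~Beckner, {\em Sharp Sobolev inequalities on the sphere and the Moser-Trudinger inequality}, Ann. of Math., 138 (1993), pp.~213--242.

\bibitem{BM}
J.~Bedrossian and N.~Masmoudi, {\em Existence, uniqueness and Lipschitz dependence for Patlak-Keller-Segel and Navier-Stokes in $\R^2$ with measure-valued initial data}, Arch. Rational Mech. Anal., 214 (2014), pp.~717--801.

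\bibitem{BCC}
A.~Blanchet, E.A.~Carlen and J.A.~Carrillo, {\em Functional inequalities, thick tails and asymptotics for the critical mass Patlak-Keller-Segel model}, J. Funct. Anal., 262 (2012), pp.~2142--2230.

\bibitem{BCM}
A.~Blanchet, J.A.~Carrillo and N.~Masmoudi, {\em Infinite time aggregation for the critical Patlak-Keller-Segel model in $\R^2$}, Comm. Pure Appl. Math., 61 (2008), pp.~1449--1481.

\bibitem{BDP}
A.~Blanchet, J.~Dolbeault and B.~Perthame, {\em Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions}, Electron. J. Differential Equations, (2006), No.~44.

\bibitem{BC}
F.~Buseghin and C.~Collot, {\em Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass}, preprint.

\bibitem{CCL}
E.A.~Carlen, J.A.~Carrillo and M.~Loss, {\em Hardy-Littlewood-Sobolev inequalities via fast diffusion flows}, Proc. Natl. Acad. Sci. USA, 107 (2010), pp.~19696--19701.

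\bibitem{CF}
E.A.~Carlen and A.~Figalli, {\em Stability for a GNS inequality and the Log-HLS inequality, with application to the critical mass Keller-Segel equation}, Duke Math. J., 162 (2013), pp.~579--625.

\bibitem{CL}
E.A.~Carlen and M.~Loss, {\em Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$}, Geom. Funct. Anal., 2 (1992), pp.~90--104.

\bibitem{CLW}
H.~Chen, J.-M.~Li and K.~Wang, {\em Blow up analysis for Keller-Segel system}, preprint, 2024.

\bibitem{ChLi}
W.~Chen and C.~Li, {\em Classification of solutions of some nonlinear elliptic equations}, Duke Math. J., 63 (1991), pp.~615--622.

\bibitem{CGMN}
C.~Collot, T.-E.~Ghoul, N.~Masmoudi and V.T.~Nguyen, {\em Refined description and stability for singular solutions of the 2D Keller-Segel system}, Comm. Pure Appl. Math., 75 (2022), pp.~1419--1516.

\bibitem{CGMN2}
C.~Collot, T.-E.~Ghoul, N.~Masmoudi and V.T.~Nguyen, {\em Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller-Segel system}, preprint, 2024.

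\bibitem{DDDMW}
J.~D\'avila, M.~del Pino, J.~Dolbeault, M.~Musso and J.~Wei, {\em Existence and stability of infinite time blow-up in the Keller-Segel system}, Arch. Rational Mech. Anal., 248 (2024).

\bibitem{HV}
M.A.~Herrero and J.J.L.~Vel\'azquez, {\em Singularity patterns in a chemotaxis model}, Math. Ann., 306 (1996), pp.~583--623.

\bibitem{JLS}
J.~Jendrej, A.~Lawrie and W.~Schlag, {\em Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi, 13 (2025).

\bibitem{LNY}
J.~L\'opez-G\'omez, T.~Nagai and T.~Yamada, {\em Non-trivial $\omega$-limit sets and oscillating solutions in a chemotaxis model in $\R^2$ with critical mass}, J. Funct. Anal., 266 (2014), pp.~3455--3507.

\bibitem{Miz}
N.~Mizoguchi, {\em Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system}, Comm. Pure Appl. Math., 75 (2022), pp.~1870--1886.

\bibitem{RS}
P.~Rapha\"el and R.~Schweyer, {\em On the stability of critical chemotactic aggregation}, Math. Ann., 359 (2014), pp.~267--377.

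\bibitem{SS}
T.~Senba and T.~Suzuki, {\em Chemotactic collapse in a parabolic-elliptic system of mathematical biology}, Adv. Differential Equations, 6 (2001), pp.~21--50.

\bibitem{Su}
T.~Suzuki, {\em Mean Field Theories and Dual Variation}, second edition, Atlantis Press, Paris, 2015.

\bibitem{Wei}
D.~Wei, {\em Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation}, J. Funct. Anal., 274 (2018), pp.~388--401.

\end{thebibliography}
\end{document}
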